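\documentclass{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[noabbrev,capitalize]{cleveref}

\title{Extremal point-line arrangements are projectively rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $n$ points and $m$ lines in $\CC^2$ form $\Delta n^{2/3}m^{2/3}$ incidences, and that this is large compared with $n+m$. We prove that a proportion $\gtrsim\Delta^3$ of the arrangement has no deformations other than projective transformations. Both the number of degrees of freedom and the proportion are best possible, and $\Delta$ may be as small as a fixed negative power of the average degree. For real arrangements we also prove that, after a projective transformation, a proportion $\gtrsim\Delta^3$ is defined over a number field that depends only on $\Delta$. The main tool is a third-order expansion of a hypercontractive inequality for a suitable measure on the incidences.
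\end{abstract}

\section{Introduction}

For a finite set $P$ of points and a finite set $L$ of lines in the plane, write $I(P,L)$ for the set of pairs $(p,\ell)\in P\times L$ with $p\in\ell$. The following bound is due to Szemer\'edi and Trotter \cite{ST} over $\RR$, and to T\'oth \cite{Toth} and Zahl \cite{Zahl} over $\CC$. See \cite{Lewko} for a recent algebraic proof.

\begin{theorem}[Szemer\'edi--Trotter]\label{thm:szt}
There is an absolute constant $C_0\ge1$ such that any $n$ points and $m$ lines in $\CC^2$ form at most $C_0(n^{2/3}m^{2/3}+n+m)$ incidences.
\end{theorem}

The inverse problem asks which arrangements come close to the first term. The classical examples are integer grids. Guth and Silier \cite{GS} found examples over quadratic fields, and Currier \cite{Currier} found examples over every number field. Structural results are known for Cartesian products and lattices \cite{SS,DSS}. For general arrangements, Solymosi \cite{Sol} found dense local subconfigurations, and Katz and Silier \cite{KS} gave a description with about $n^{1/3}$ parameters when $m=n$.

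Our starting point is a theorem of Currier, Solymosi and Yu \cite{CSY}. Consider the variety of all placements of the points of $P$ in $\CC^2$ that keep collinear each triple lying on a line of $L$. Following \cite{DGOS,CSY}, call $(P,L)$ \emph{$r$-rigid} if every irreducible component of this variety through $P$ has dimension at most $r$. It is proved in \cite{CSY} that if a real arrangement has $\Delta n^{2/3}m^{2/3}$ incidences, and $n^2/m$ and $m^2/n$ are large in terms of $\Delta$, then $(P',L)$ is $O_\Delta(1)$-rigid for some $P'\subseteq P$ of size $\Omega_\Delta(n)$. Projective transformations account for $8$ degrees of freedom. We show that there are no others, even infinitesimally.

We work in the projective plane, with points as column vectors and lines as row vectors. A \emph{configuration} is a subset $E\subseteq I(P,L)$, viewed as a bipartite graph on $P\cup L$.

\begin{definition}
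A \emph{motion} of $E$ consists of vectors $\dot p\in\CC^3/\langle p\rangle$ for $p\in P$ and $\dot\ell\in(\CC^3)^*/\langle\ell\rangle$ for $\ell\in L$ such that $\dot\ell p+\ell\dot p=0$ whenever $(p,\ell)\in E$. It is \emph{trivial} if $\dot p=Mp$ and $\dot\ell=-\ell M$ for a single $3\times3$ matrix $M$. We call $E$ \emph{projectively rigid} if all its motions are trivial.
\end{definition}

This is infinitesimal rigidity under projective transformations, as studied in \cite{BLS}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $0<\Delta\le1/2$, let $P$ and $L$ be sets of $n$ points and $m$ lines in $\CC^2$, and let $E\subseteq I(P,L)$ be nonempty with
\begin{equation}\label{eq:hyp}
|E|\ge\Delta n^{2/3}m^{2/3}\qquad\text{and}\qquad |E|\ge\Delta^{-C}(n+m).
\end{equation}
Then there are $P'\subseteq P$ and $L'\subseteq L$ such that $E'=E\cap(P'\times L')$ is a projectively rigid configuration on $P'\cup L'$, and\footnote{We write $A\lesssim B$ if $A=O(B)$, and $A\approx B$ if also $B\lesssim A$. Implied constants are absolute unless a subscript says otherwise.}
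\begin{equation}\label{eq:size}
|P'|\gtrsim\Delta^3n,\qquad |L'|\gtrsim\Delta^3m,\qquad |E'|\gtrsim\Delta^3|E|.
\end{equation}
In particular, $(P',L)$ is $8$-rigid.
\end{theorem}

The second condition in \eqref{eq:hyp} follows from the first when $n^2/m$ and $m^2/n$ are at least $8\Delta^{-3C-3}$, so the whole range of \cite{CSY} is covered. The theorem also allows polynomial losses. For small $\eps>0$ and large $n$, any $n$ points and $n$ lines with $n^{4/3-\eps}$ incidences contain an $8$-rigid set of $\gtrsim n^{1-3\eps}$ points.

The factor $\Delta^3$ is optimal. Take $t$ generic projective images of a large extremal grid, so that $\Delta\approx t^{-1/3}$. The copies move independently, and each nonempty part of a copy has at least two degrees of freedom. Hence a projectively rigid subconfiguration meets at most four copies.

Our second result is a partial converse to Currier's construction. For a field $K\subseteq\RR$, a \emph{$K$-plane} is the image of the points and lines of $\PP^2(K)$ under a real projective transformation.

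\begin{theorem}\label{thm:field}
There is an absolute constant $C$ such that for every $0<\Delta\le1/2$ there is a number field $K\subseteq\RR$, depending only on $\Delta$, with the following property. If a nonempty configuration $E\subseteq I(P,L)$ in $\RR^2$ satisfies \eqref{eq:hyp}, then some $K$-plane contains sets $P'\subseteq P$ and $L'\subseteq L$ for which \eqref{eq:size} holds with $E'=E\cap(P'\times L')$.
\end{theorem}

No single field works for all $\Delta$. Indeed, by the multidimensional Szemer\'edi theorem \cite{FK}, any positive proportion of a large grid from \cite{Currier} over $\QQ(\theta)$, with $\theta$ a real irrational algebraic integer, contains a horizontal homothetic copy of $\{0,1,2,\theta\}$. The cross-ratio of these four points generates $\QQ(\theta)$.

These results fall short of a full inverse theorem. That would also require a sharp bound on the heights of the coordinates, placing a large part of the arrangement densely in a lattice example, and we do not prove one. We also do not determine the best constant $C$, which our proof obtains by compactness.

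The proof of \cref{thm:main} uses neither a cell decomposition nor the rank bound of \cite{DGOS}. We reweight the incidences so that they almost satisfy \cref{thm:szt} with constant $1$. Every planar arrangement gives a case of equality in the second-order expansion of this inequality, and a nontrivial motion would give another. The third-order expansion shows that the two are incompatible.

Several ingredients are borrowed. Radial isotropic position is due to Barthe \cite{Barthe} and Forster \cite{Forster}, and a related scaling is used in \cite{DGOS}. The second-order consequence of hypercontractivity is classical \cite{AG}. Our inequality is a discrete relative of the $L^{3/2}\to L^3$ bound for the Radon transform, whose extremizers were found by Christ \cite{Christ}. \Cref{prop:closed} adapts the last step of \cite{CSY}. For \cref{thm:field} we use cells as in \cite{Sol,KS,CSY} and partitions of bounded degree as in \cite{SolTao}. Outlines appear at the start of \cref{sec:main,sec:field}.

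\section{Preliminaries}

Call a nonempty configuration $E$ on $n$ points and $m$ lines \emph{$(\Delta,d)$-rich} if $|E|\ge\Delta(nm)^{2/3}$ and $|E|\ge d(n+m)$. Isolated vertices are allowed. We always take $\Delta\le1/2$, so factors $\Delta^{O(1)}$ absorb absolute constants. The following consequence of \cref{thm:szt} will be used often.
\begin{equation}\label{eq:many}
\parbox{0.85\textwidth}{If $E$ is $(\Delta,d)$-rich and $\gamma d\ge2C_0$, then any $\gamma|E|$ edges of $E$ involve $\gtrsim(\gamma\Delta)^{3/2}n$ points and $\gtrsim(\gamma\Delta)^{3/2}m$ lines.}
\end{equation}

The \emph{core} $E_0$ of $E$ is what remains after repeatedly deleting points of degree less than $|E|/4n$ and lines of degree less than $|E|/4m$. It is an induced subgraph with $|E_0|\ge|E|/2$.

A set $X$ of vertices of a graph is \emph{closed} if every vertex outside $X$ has at most one neighbor in $X$. Since two points determine a line and two lines determine a point, the vertices at which a motion vanishes form a closed set. So do the vertices lying in a $K$-plane. If $X$ is closed in $E_0$ and $X'$ is closed in the induced subgraph $E_0[X]$, then $X'$ is closed in $E_0$.

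Let $E$ be $(\Delta,d)$-rich. A set of vertices of $E_0$ consisting of $\alpha n$ points and $\beta m$ lines is \emph{large} if $\max(\alpha,\beta)\ge16C_0/d$.

\begin{proposition}\label{prop:closed}
If $X$ is large and closed in $E_0$, then $\alpha,\beta\gtrsim\Delta^3$ and $|E_0[X]|\gtrsim\Delta^3|E|$.
\end{proposition}
\begin{proof}
By symmetry assume $\beta\ge\alpha$, so that $C_0(n+m)\le\beta|E|/16$. The lines of $X$ lie in at least $\beta|E|/4$ edges of $E_0$, and at most $n$ of these leave $X$. Together with \cref{thm:szt}, this gives
\[
\frac{\beta|E|}{8}\le|E_0[X]|\le\frac{C_0(\alpha\beta)^{2/3}|E|}{\Delta}+\frac{\beta|E|}{16}.
\]
Hence $\alpha^2\gtrsim\Delta^3\beta$. As $\beta\ge\alpha$ and $\beta>0$, we get $\beta\ge\alpha\gtrsim\Delta^3$, and the bound on $|E_0[X]|$ follows.
\end{proof}

Next we record two consequences of rigidity. A \emph{frame} is a set of four points with no three collinear. If $P$ contains no frame, then all but at most one of its points are collinear. Thus $P$ contains a frame whenever $|E|>2(n+m)$.

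\begin{proposition}\label{prop:conseq}
Let $E$ be a projectively rigid configuration on $P\cup L$.
\begin{enumerate}
\item[(a)] If $P\subseteq\CC^2$, then $(P,\tilde L)$ is $8$-rigid for every $\tilde L\supseteq L$.
\item[(b)] For each $s$ there is a number field $K_s\subseteq\RR$, depending only on $s$, such that if $E$ is real, has at most $s$ vertices and contains a frame, then $P\cup L$ lies in a $K_s$-plane.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $(\dot p)_{p\in P}$ solve the linearized collinearity equations. For $\ell\in L$, choose $\dot\ell$ so that $\dot\ell p+\ell\dot p=0$ at two neighbors $p,q$ of $\ell$, or at all neighbors if there are fewer than two. For a further neighbor $r=\lambda p+\mu q$, the linearization of $\det(p,q,r)=0$ reads $\ell\dot r=\lambda\ell\dot p+\mu\ell\dot q$, which gives $\dot\ell r+\ell\dot r=0$. We obtain a motion, and it is trivial. The Zariski tangent space at $P$ therefore has dimension at most $8$.

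(b) Move the frame to the standard frame by a real projective transformation. The configuration becomes a point of the variety over $\QQ$ defined by the equations $\ell p=0$, $(p,\ell)\in E$, and by the position of the frame. A tangent vector there is a motion vanishing on the frame. Its matrix $M$ has four eigenvectors in general position, so $M$ is scalar and the motion is zero. Our point is therefore isolated. For each $s$ there are finitely many such varieties, and each has finitely many isolated points, all algebraic. Let $K_s$ be generated by the coordinates of the real ones.
\end{proof}

We include a proof of the case of radial isotropic position \cite{Barthe,Forster} that we need.

\begin{proposition}\label{prop:iso}
Let $p$ be a random point of $\PP^2(\CC)$ with finite support, such that every line has probability less than $1/3$. After a projective transformation, the unit vectors representing $p$ satisfy $\EE\,pp^*=\Id/3$.
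\end{proposition}
\begin{proof}
By compactness there is $c\in(0,1)$ such that, for every unit vector $\xi$, the points of the support with $|\xi^*p|<c$ are collinear. They have probability at most some fixed $\mu<1/3$. If $g\in SL_3(\CC)$ has operator norm $s$, then $|gp|\ge s^{-2}$, and $|gp|\ge s|\xi^*p|$ for a top singular vector $\xi$. Hence $\EE\log|gp|\ge(1-3\mu)\log s+\log c$, so $\EE\log|gp|$ attains a minimum on $SL_3(\CC)$. Apply a minimizer and renormalize. Differentiating along $e^{tH}$ gives $\EE\,p^*Hp=0$ for every traceless Hermitian $H$, as required.
\end{proof}

To describe motions in a way that survives limits, take unit representatives and put
\[
\Pi=pp^*,\qquad\Lambda=\ell^*\ell,\qquad V=(\Id-\Pi)\dot p\,p^*,\qquad W=-\ell^*\dot\ell\,(\Id-\Lambda).
\]
For an incident pair we have $\Lambda\Pi=0$, $\Lambda V=(\ell\dot p)\ell^*p^*$ and $W\Pi=-(\dot\ell p)\ell^*p^*$. A motion therefore satisfies
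\begin{equation}\label{eq:motion}
V=(\Id-\Pi)V\Pi,\qquad W=\Lambda W(\Id-\Lambda),\qquad\Lambda V=W\Pi.
\end{equation}
The trivial motions are $V_M=(\Id-\Pi)M\Pi$ and $W_M=\Lambda M(\Id-\Lambda)$. We give matrices the inner product $\langle A,B\rangle=\Real\tr(AB^*)$ and the corresponding norm $|A|$. The next proposition is the heart of the paper.

\begin{proposition}\label{prop:exact}
Let $x,y$ be random variables such that, for all measurable $\phi$ and $\psi$,
\begin{equation}\label{eq:hyper}
\EE|\phi(x)\psi(y)|\le\|\phi(x)\|_{3/2}\|\psi(y)\|_{3/2}.
\end{equation}
Let $\Pi=\Pi(x)$ and $\Lambda=\Lambda(y)$ be orthogonal projections of rank one on $\CC^3$, with $\Lambda\Pi=0$ and $\EE\,\Pi=\Id/3$.
\begin{enumerate}
\item[(a)] We have $\EE[\Lambda\mid x]=\frac12(\Id-\Pi)$ and $\EE[\Pi\mid y]=\frac12(\Id-\Lambda)$.
\item[(b)] If $V=V(x)$ and $W=W(y)$ have finite fourth moments and satisfy \eqref{eq:motion}, then $V=V_M$ almost surely for some constant matrix $M$.
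\end{enumerate}
\end{proposition}
\begin{proof}
Let $f(x)$ and $g(y)$ be real, with mean zero and finite fourth moments. For all real $s$ we have $|1+s|^{3/2}=1+\frac32s+\frac38s^2-\frac1{16}s^3+O(s^4)$. Applying \eqref{eq:hyper} to $1+tf$ and $1+tg$ gives, as $t\to0$,
\[
t^2\,\EE fg\le\frac{t^2}{4}(\EE f^2+\EE g^2)-\frac{t^3}{24}(\EE f^3+\EE g^3)+O_{f,g}(t^4).
\]
So the quadratic form $q(f,g)=\EE f^2+\EE g^2-4\EE fg$ is nonnegative. Its zeros form a linear space $\mathcal N$, and every $(f,g)\in\mathcal N$ satisfies $\EE[g\mid x]=f/2$ and $\EE[f\mid y]=g/2$. Since $t$ may have either sign, the cubic form $\EE f^3+\EE g^3$ vanishes on $\mathcal N$. By polarization,
\begin{equation}\label{eq:third}
\EE f_1f_2f_3+\EE g_1g_2g_3=0\qquad\text{for all }(f_1,g_1),(f_2,g_2),(f_3,g_3)\in\mathcal N.
\end{equation}
For matrix-valued pairs, let $q$ denote the sum of $q$ over the real coordinates. If this sum is zero, then each coordinate pair lies in $\mathcal N$.

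(a) Put $\Pi_0=\Pi-\Id/3$ and $\Lambda_0=\Lambda-\EE\Lambda$. Then $|\Pi_0|^2=2/3$, $\EE|\Lambda_0|^2=1-|\EE\Lambda|^2$ and $\EE\langle\Pi_0,\Lambda_0\rangle=-1/3$. Thus
\[
0\le q(\Pi_0,-\Lambda_0)=\tfrac13-|\EE\Lambda|^2.
\]
A matrix of trace $1$ has squared norm at least $1/3$, with equality only for $\Id/3$. Hence $\EE\Lambda=\Id/3$ and $q(\Pi_0,-\Lambda_0)=0$. It follows that $\EE[\Lambda_0\mid x]=-\Pi_0/2$ and $\EE[\Pi_0\mid y]=-\Lambda_0/2$, which is (a).

(b) Subtract from $(V,W)$ a pair $(V_M,W_M)$ minimizing $\EE|V-V_M|^2$. This preserves \eqref{eq:motion}. Now $\langle\EE V,M\rangle=\EE\langle V,V_M\rangle=0$ for every $M$, so $\EE V=0$. We must show that $V=0$.

Put $U=\Lambda V=W\Pi$. By (a) and \eqref{eq:motion}, $\EE[U\mid x]=V/2$ and $\EE[U\mid y]=W/2$. In particular $\EE W=0$. Moreover, \eqref{eq:motion} gives
\[
|U|^2=\langle U,V\rangle=\langle U,W\rangle=\langle V,W\rangle .
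\]
Taking expectations, $\EE\langle V,W\rangle=\frac12\EE|V|^2=\frac12\EE|W|^2$. So $q(V,W)=0$.

We may now apply \eqref{eq:third} to the pairs $(\Pi_0,-\Lambda_0)$, $(V,W)$, $(V,W)$, contracting with the real trilinear form $(A,Y,Z)\mapsto\Real\tr(YAZ^*)$. Since $V\Pi=V$ and $W\Lambda=0$, we obtain
\[
0=\EE\tr(V\Pi_0V^*)-\EE\tr(W\Lambda_0W^*)=\tfrac23\EE|V|^2+\tfrac13\EE|W|^2.
\]
Hence $V=0$ almost surely.
\end{proof}

Finally, \cref{thm:field} uses polynomial partitioning in dimensions $j=2$ and $j=3$.

\begin{theorem}[{Guth--Katz \cite[Theorem 4.1]{GK}}]\label{thm:part}
Given $n$ points in $\RR^j$ and $D\ge1$, there is a nonzero polynomial $H$ of degree at most $D$ such that $\RR^j\setminus Z(H)$ is a union of $O_j(D^j)$ disjoint open cells, each containing $O_j(n/D^j)$ of the points.
\end{theorem}

\section{Proof of the Main Theorem}\label{sec:main}

The argument has three parts.
\begin{itemize}
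\item We solve an extremal problem to find a probability measure on the incidences that satisfies \eqref{eq:hyper} up to a small error and is not too concentrated.
\item By compactness and \cref{prop:exact}, every motion is trivial on most of the points, as weighted by such a measure.
\item We pass to a minimal closed set of large measure. On this set every motion is trivial, and \cref{prop:closed} gives its size.
\end{itemize}

\begin{proof}[Proof of \cref{thm:main}]
Call a probability measure $\nu$ on a configuration with $n$ points and $m$ lines \emph{$\eps$-sharp} if
\begin{enumerate}
\item[(i)] every edge has measure at most $\eps/(n+m)$, and
\item[(ii)] $\EE_\nu\,\phi(p)\psi(\ell)\le\|\phi\|_{L^{3/2}(\nu)}\|\psi\|_{L^{3/2}(\nu)}+\eps$ for all $\phi\colon P\to[0,1]$ and $\psi\colon L\to[0,1]$.
\end{enumerate}
Sets of points or lines are measured by the marginals of $\nu$. Changing a measure by $\eta$ in total variation changes each norm in (ii) by at most $\eta^{2/3}$.

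\paragraph{Step 1: Find a sharp measure.}

\begin{claim}\label{cl:weights}
For every $\eps>0$ there is $A$ such that every $(\Delta,\Delta^{-2A})$-rich configuration $F$ carries an $\eps$-sharp measure giving each edge mass at most $\Delta^{-A}/|F|$.
\end{claim}
\begin{proof}
Take $\eta$ small in terms of $\eps$, and $A$ large in terms of $\eta$. For $f\colon P\to[0,1]$ and $g\colon L\to[0,1]$, let $\|f\|$ and $\|g\|$ be the $L^{3/2}$ norms for the uniform probability measures, and put
\[
B(f,g)=\frac1{|F|}\sum_{(p,\ell)\in F}f(p)g(\ell),\qquad\kappa=\frac{C_0(n+m)}{|F|}\le C_0\Delta^{2A}.
\]
For indicator functions, \cref{thm:szt} gives $B(f,g)\le C_0\Delta^{-1}\|f\|\|g\|+\kappa$. In general $f=\int_0^1 1_{f>t}\,dt$, and $\|1_{f>t}\|\le\min(1,\|f\|/t)\le(\|f\|/t)^{1-\eta}$. Therefore
\begin{equation}\label{eq:layer}
B(f,g)\le C_0\eta^{-2}\Delta^{-1}(\|f\|\|g\|)^{1-\eta}+\kappa.
\end{equation}
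Choose $(f,g)$ to maximize
\[
\frac{B(f,g)-\kappa}{(\|f\|\|g\|)^{1-2\eta}}
\]
on the compact set where $B\ge\kappa$. The constant functions show that the maximum is at least $1/2$. By \eqref{eq:layer}, $(\|f\|\|g\|)^\eta\ge\eta^2\Delta/2C_0$, and so $B(f,g)\ge\frac12\|f\|\|g\|\ge\Delta^A$. Define
\[
\nu(p,\ell)=\frac{f(p)g(\ell)}{|F|\,B(f,g)}\le\frac{\Delta^{-A}}{|F|}\le\frac{\Delta^A}{n+m}.
\]
This measure satisfies (i).

Let $\mu_P$ and $\mu_L$ be the probability measures proportional to $f^{3/2}$ and $g^{3/2}$. Compare the maximizer with $(f\phi,g\psi)$. Using $\kappa/B(f,g)\le\eta$ and $u^{1-2\eta}\le u+2\eta$ for $u\in[0,1]$, we get
\begin{equation}\label{eq:almost}
\EE_\nu\,\phi\psi\le\|\phi\|_{L^{3/2}(\mu_P)}\|\psi\|_{L^{3/2}(\mu_L)}+3\eta.
\end{equation}
For $S\subseteq P$, take $\phi=1-t1_S$ and $\psi=1$ with $t=\sqrt\eta$. Since $(1-t)^{3/2}\le1-\frac32t+\frac12t^2$ and $(1-u)^{2/3}\le1-\frac23u$, this gives
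\[
1-t\nu(S)\le1-(t-t^2/3)\mu_P(S)+3\eta.
\]
Hence $\mu_P(S)\le\nu(S)+4\sqrt\eta$. The same holds for $\mu_L$. So $\mu_P$ and $\mu_L$ are within $4\sqrt\eta$ of the marginals of $\nu$ in total variation, and \eqref{eq:almost} implies (ii).
\end{proof}

\paragraph{Step 2: Every motion is mostly trivial.}

\begin{claim}\label{cl:compact}
There is an absolute $\eps_0>0$ such that, if a configuration carries an $\eps_0$-sharp measure, then each of its motions agrees with a trivial motion on a set of points of measure at least $0.99$.
\end{claim}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $\eps$-sharp measures, where $\eps\to0$. At most $n+m$ edges have their point on any given line of the plane, so by (i) each line contains points of total measure at most $\eps$. By \cref{prop:iso} we may assume that $\EE\,\Pi=\Id/3$.

In each counterexample, consider the minimum of $\max_{p\in S}|V-V_M|$ over matrices $M$ and sets $S$ of measure at least $0.99$. It is attained, because there are finitely many $S$ and each gives a distance to a linear subspace. By assumption it is positive. After subtracting a trivial motion and scaling, we may assume that
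\begin{equation}\label{eq:normal}
\Pr(|V|\le1)\ge0.99\qquad\text{and}\qquad\Pr(|V-V_M|<1)<0.99\quad\text{for every }M.
\end{equation}

Put $\tilde V=V/(1+|V|)$ and $\tilde W=W/(1+|W|)$. The variables $x=(\Pi,\tilde V)$ and $y=(\Lambda,\tilde W)$ take values in fixed compact sets, so along a subsequence their joint law converges weakly. In the limit we still have $\EE\,\Pi=\Id/3$, $\Lambda\Pi=0$, and the closed conditions
\begin{equation}\label{eq:tilde}
\tilde V=(\Id-\Pi)\tilde V\Pi,\qquad\tilde W=\Lambda\tilde W(\Id-\Lambda),\qquad(1-|\tilde W|)\Lambda\tilde V=(1-|\tilde V|)\tilde W\Pi.
\end{equation}
By (ii), the limit satisfies \eqref{eq:hyper} for continuous functions, and hence by approximation for all measurable ones.

We check that the limiting motion is finite and has all moments. Let $r=|\tilde V|/(1-|\tilde V|)$ and $s=|\tilde W|/(1-|\tilde W|)$, with values in $[0,\infty]$, and put $\alpha(t)=\Pr(r>t)$ and $\beta(t)=\Pr(s>t)$. By \cref{prop:exact}(a), $\EE[|\Lambda\tilde V|^2\mid x]=|\tilde V|^2/2$. As $|\Lambda\tilde V|\le|\tilde V|$, the event $|\Lambda\tilde V|\ge|\tilde V|/2$ has conditional probability at least $1/3$ given $x$. On this event, \eqref{eq:tilde} gives $s\ge r/2$. Using \eqref{eq:hyper}, we find
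\[
\alpha(t)/3\le\Pr(r>t,\ s>t/2)\le\bigl(\alpha(t)\beta(t/2)\bigr)^{2/3}.
\]
Thus $27\alpha(t)\le(27\beta(t/2))^2$, and symmetrically $27\beta(t)\le(27\alpha(t/2))^2$. Since $\alpha(1)\le0.01$ by \eqref{eq:normal}, both $\alpha(4^j)$ and $\beta(2\cdot4^j)$ are at most $0.27^{4^j}$ for all $j\ge0$.

So $V=\tilde V/(1-|\tilde V|)$ and $W=\tilde W/(1-|\tilde W|)$ are almost surely defined, have finite moments, and satisfy \eqref{eq:motion}. By \cref{prop:exact}(b), $V=V_M$ almost surely for some $M$. The event that $|\tilde V|<1$ and $|V-V_M|<1$ is open and has limiting probability $1$. Its probability therefore tends to $1$ along the subsequence, contradicting \eqref{eq:normal}.
\end{proof}

\paragraph{Step 3: Pass to a minimal closed set.}
Fix $\eps>0$ small in terms of $\eps_0$, and let $A$ be given by \cref{cl:weights}. If $C\ge4A+1$, then the core $E_0$ is $(\Delta^2,\Delta^{-4A})$-rich. It therefore carries an $\eps$-sharp measure $\nu$ giving each edge mass at most $\Delta^{-2A}/|E_0|$.

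Let $X$ be minimal under inclusion among the closed sets of $E_0$ whose points have measure at least $0.9$. Let $\gamma$ be the measure of the edges with an endpoint outside $X$. Since $X$ is closed, (i) shows that the edges with exactly one endpoint outside $X$ have measure at most $\eps$. In particular $\gamma\le0.1+\eps\le1/8$. Applying (ii) to the indicators of the points and lines outside $X$ gives
\[
\gamma-\eps\le\gamma^{4/3}+\eps\le\gamma/2+\eps.
\]
So $\gamma\le4\eps$. For $\eps$ small enough, $\nu$ conditioned on $E_0[X]$ is thus an $\eps_0$-sharp measure on $E_0[X]$.

Take any motion of $E_0[X]$. By \cref{cl:compact}, after subtracting a trivial motion, it vanishes on points of $\nu$-measure at least $0.99(1-4\eps)\ge0.9$. The vertices at which it vanishes form a closed set in $E_0[X]$, and hence in $E_0$. By minimality this set is $X$. Therefore $E_0[X]$ is projectively rigid.

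Finally, $|E_0[X]|\ge\Delta^{2A}|E|/4$, so by \eqref{eq:many} the set $X$ contains at least $\Delta^{O(1)}n$ points. If $C$ is sufficiently large, $X$ is large with respect to $d=\Delta^{-C}$, and \cref{prop:closed} gives \eqref{eq:size} for $P'=P\cap X$ and $L'=L\cap X$. The last assertion of the theorem is \cref{prop:conseq}(a).
\end{proof}

\section{Proof of the Number Field Theorem}\label{sec:field}

\Cref{thm:main} and \cref{prop:conseq}(b) already give a number field, but it may depend on the arrangement. We remove this dependence as follows.
\begin{itemize}
\item Partitioning the plane and then the dual plane produces rich configurations of bounded size. Their rigid parts lie in $K$-planes for one fixed field $K$.
\item Inside one cell of the first partition, we collect such parts until they cover many lines. Different lines may use different $K$-planes.
\item An automorphism of $\CC$ fixing $K$ then acts projectively on each of these lines. A partition of $\RR^3$ shows that it acts projectively on a large set, which must lie in a single $K$-plane.
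\item \Cref{prop:closed} spreads this conclusion from the cell to the whole arrangement.
\end{itemize}

\begin{proof}[Proof of \cref{thm:field}]
Below, $A$ and $C$ are sufficiently large absolute constants, chosen in that order. Exponents written $O(1)$ do not depend on them. In Steps 1--3, $n$ and $m$ denote the numbers of points and lines of the configuration $F$ under discussion.

\paragraph{Step 1: Pass to a cell.}

\begin{claim}\label{cl:cell}
Let $F$ be a real configuration with $|F|\ge8n$, and let $1\le D\le|F|/8m$. Then $F$ has a subconfiguration with $\lesssim n/D^2$ points, $\lesssim m/D$ lines and $\gtrsim|F|/D^2$ edges.
\end{claim}
\begin{proof}
Since $|F|\le n+m^2$, we have $|F|\le2m^2$. Hence $D^2\le|F|/32$ and $D\le m/4$. Apply \cref{thm:part} to the points. The lines not contained in $Z(H)$ have at most $mD$ incidences on $Z(H)$. At most $D$ lines are contained in $Z(H)$, and they have at most $n+D^2$ incidences. So at least half of the edges have their point in a cell.

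Suppose that cell $i$ contains $e_i$ edges, involving $m_i$ lines. Each line meets at most $D+1$ cells, so $\sum_i(m_i+m/D)\lesssim mD$. Some cell therefore has $e_i\gtrsim|F|(m_i+m/D)/(mD)$. Keep its points and its $\min(m_i,\lceil m/D\rceil)$ lines of highest degree.
\end{proof}

\paragraph{Step 2: Lift to three dimensions.}
Here we identify a nonvertical line $\ell$ with the affine function $y=\ell(x)$.

\begin{claim}\label{cl:lift}
Let $F$ be a $(\delta,\delta^{-A_0})$-rich configuration in $\RR^2$ with no vertical lines, where $A_0$ is a sufficiently large absolute constant. Let $z\colon P\to\RR$. Suppose that each line $\ell$ has a quotient $R_\ell$ of real polynomials of degree at most $2$ such that $R_\ell(x)$ is defined and equals $z(p)$ at every neighbor $p=(x,y)$ of $\ell$. Let $\Gamma_\ell$ be the curve $(x,\ell(x),R_\ell(x))$.

Then there are $F'\subseteq F$ with $|F'|\ge\delta^{O(1)}|F|$ and a polynomial $G(x,y,z)$ of degree at most $\delta^{-O(1)}$ such that, for every $(p,\ell)\in F'$, $G$ vanishes on $\Gamma_\ell$ and $\partial_zG(p,z(p))\ne0$.
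\end{claim}
\begin{proof}
Apply \cref{thm:part} to the points $(p,z(p))$, with $D$ an integer equal to a sufficiently large constant multiple of $\delta^{-3}$, rounded up. A polynomial of degree at most $D$ either vanishes on $\Gamma_\ell$ or has at most $3D$ zeros on it. A curve not contained in $Z(H)$ therefore meets $O(D)$ cells. Suppose that cell $i$ contains $n_i$ points and meets $m_i$ curves. Apply \cref{thm:szt} to the corresponding points and lines in the plane. By H\"older's inequality, the number of edges $(p,\ell)$ with $\Gamma_\ell\not\subseteq Z(H)$ is
\[
\lesssim\sum_i(n_im_i)^{2/3}+n+Dm\lesssim\Bigl(\frac n{D^3}\Bigr)^{2/3}(Dm)^{2/3}(D^3)^{1/3}+n+Dm=\frac{(nm)^{2/3}}{D^{1/3}}+n+Dm.
\]
So there are at most $|F|/4$ such edges, and we discard them. For at most $D$ lines, the whole vertical plane over the line lies in $Z(H)$. We discard their edges as well, of which there are at most $n+D^2\le|F|/4$.

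For each remaining line there is $0\le j<D$ such that $\partial_z^jH$ vanishes on $\Gamma_\ell$ and $\partial_z^{j+1}H$ does not. One value of $j$ accounts for at least $|F|/2D$ edges. Put $G=\partial_z^jH$, and remove the at most $3Dm\le|F|/4D$ of these edges at which $\partial_zG$ vanishes.
\end{proof}

\paragraph{Step 3: Glue $K$-planes.}

\begin{claim}\label{cl:glue}
Let $K\subseteq\RR$ be a number field, and let $F$ be a real $(\delta,\delta^{-A})$-rich configuration. Suppose that each line lies, together with its neighbors, in some $K$-plane. Then a single $K$-plane contains at least $\delta^{O(1)}m$ nonisolated lines of $F$.
\end{claim}
\begin{proof}
Choose coordinates so that all points lie in $\RR^2$ and no line is vertical or at infinity. By \eqref{eq:many}, the vertex set of the core $F_0$ is large with respect to $d=\delta^{-A}$. Let $X$ be a minimal large closed set in $F_0$. By \cref{prop:closed}, $X$ contains $\gtrsim\delta^3m$ lines and $|F_0[X]|\gtrsim\delta^3|F|$. In particular $X$ contains a frame.

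Fix an automorphism $\tau$ of $\CC$ that is the identity on $K$, acting on coordinates. We show that $\tau$ agrees on $X$ with a complex projective transformation.

If $\ell$ and its neighbors lie in $g_\ell\PP^2(K)$, then $\tau$ acts on them as the projective transformation $h_\ell=\tau(g_\ell)g_\ell^{-1}$. Let $z_1,\dots,z_4$ be the real and imaginary parts of the two coordinates of $\tau(p)$. Each $z_i$ satisfies the hypothesis of \cref{cl:lift}, with $R_\ell$ the corresponding component of $h_\ell$ restricted to $\ell$. Apply that claim four times in succession, starting from $F_0[X]$. We obtain $F'\subseteq F_0[X]$ with $|F'|\ge\delta^{O(1)}|F|$, and polynomials $G_1,\dots,G_4$ of degree at most $D=\delta^{-O(1)}$.

Call a point \emph{good} if it has more than $3D$ neighbors in $F'$. The other points lie in at most $3Dn\le|F'|/2$ edges. By \eqref{eq:many}, there are at least $\delta^{O(1)}n$ good points.

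Let $p$ be good. By the implicit function theorem, the equations $G_i=0$ define a real analytic map $\Phi$ from a neighborhood of $p$ in $\RR^2$ to $\CC^2$, with $\Phi(p)=\tau(p)$. By uniqueness, $\Phi$ agrees near $p$ with $h_\ell$ on each $F'$-neighbor $\ell$ of $p$. Write
\[
\Phi(p+w)=\tau(p)+S(w)+Q(w)+O_\Phi(|w|^3),
\]
where $S$ is linear and $Q$ is quadratic. If $w\ne0$ is parallel to such a line $\ell$, then
\[
h_\ell(p+tw)=\tau(p)+\frac{tu}{1-ct}
\]
for some $c\in\CC$ and some nonzero vector $u$ parallel to $\tau(\ell)$. So $S(w)=u$ and $Q(w)=cu$. The lines $\tau(\ell)$ are distinct, so $S$ is invertible as a complex matrix. The cubic form $\det(S(w),Q(w))$ vanishes in at least four directions, and hence identically. The two components of $S$ are coprime, so $Q(w)=c(w)S(w)$ for a linear form $c$. Thus the projective transformation
\[
g_p(p+w)=\tau(p)+\frac{S(w)}{1-c(w)}
\]
agrees with $h_\ell$ on every $F'$-neighbor $\ell$ of $p$.

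The four real components $g_{p,i}$ of $g_p$ are quotients of real polynomials of degree at most $2$. The rational function $G_i(x,y,g_{p,i}(x,y))$ has a numerator of degree at most $3D$ that vanishes on more than $3D$ lines, so it is zero. Hence $g_{p,i}$ is one of the at most $D$ roots of $G_i$, viewed as a polynomial in $z$ over $\RR(x,y)$. There are consequently at most $D^4$ different maps $g_p$. One of them, say $g$, agrees with $\tau$ on at least $\delta^{O(1)}n$ points of $X$.

The vertices of $X$ on which $g$ and $\tau$ agree form a closed set, since both maps preserve joins and intersections. This set is large, so by minimality it is $X$.

Now move a frame in $X$ to the standard frame by a real projective transformation. In the new coordinates each $\tau$ still acts on $X$ projectively, and it fixes the frame. It therefore fixes every element of $X$. The fixed field of $\mathrm{Aut}(\CC/K)$ is $K$, so $X$ is defined over $K$ in these coordinates.
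\end{proof}

\paragraph{Step 4: Cover a cell by bounded rigid pieces.}
We return to the configuration $E$ of the theorem, with $n$ points and $m$ lines. By duality assume that $n\le m$. Put
\[
k=\Delta^{-C},\qquad a=\frac{|E|}m,\qquad b=\frac{|E|}n,\qquad\theta=\frac{n^2m^2}{|E|^3}.
\]
Then $k\le a\le b$ and $\theta\le\Delta^{-3}$. Also $n=\theta a^2b$, $m=\theta ab^2$ and $|E|=\theta a^2b^2$.

Apply \cref{cl:cell} to the core $E_0$ with $D=a/k$. After adding isolated vertices if necessary, we get a configuration $E_1\subseteq E_0$ on $n_1$ points and $m_1$ lines, where
\[
n_1\approx\theta k^2b,\qquad m_1\approx\theta kb^2,\qquad|E_1|\gtrsim\theta k^2b^2\approx km_1.
\]
Note that $km_1\gtrsim\Delta(n_1m_1)^{2/3}$ and $m_1\gtrsim n_1$.

Consider any subset of $E_1$ containing at least half of its edges. The dual of \cref{cl:cell}, with $D=b/k$, finds in it a configuration with $\lesssim\theta k^3$ vertices and $\gtrsim\theta k^4$ edges. This configuration is $(c\Delta,ck)$-rich for an absolute $c>0$. By \cref{thm:main}, it contains a projectively rigid \emph{piece} with $\gtrsim\Delta^3\theta k^4$ edges. The piece has at least $\Delta^{O(1)}k$ times as many edges as vertices, so it contains a frame. It has at most $s=O(k^3\Delta^{-3})$ vertices, so by \cref{prop:conseq}(b) it lies in a $K$-plane, where $K=K_s$. This field depends only on $\Delta$.

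Choose such a piece, delete from $E_1$ every edge at its lines, and repeat while at least half of the edges remain. By \eqref{eq:many}, the pieces together contain at least $\Delta^{O(1)}m_1$ lines. Their union $F$ therefore has at least $\Delta^{O(1)}km_1$ edges. On the vertex set of $E_1$, it is $(\delta,\delta k)$-rich for some $\delta=\Delta^{O(1)}$. All edges of $F$ at a given line belong to one piece, so each line lies with its neighbors in a $K$-plane.

\paragraph{Step 5: Return to the whole arrangement.}
For $C$ large we have $\delta k\ge\delta^{-A}$, so \cref{cl:glue} applies to $F$. It gives a $K$-plane containing at least $\Delta^{O(1)}m_1\ge\Delta^{O(1)}(k/a)m$ lines of $E_0$. Let $X$ be the closed set of all vertices of $E_0$ in this $K$-plane. The configuration $E$ is $(\Delta,a/2)$-rich, and $\Delta^{O(1)}k\ge32C_0$ once $C$ is large. So $X$ is large with respect to $d=a/2$, and \cref{prop:closed} gives \eqref{eq:size} for $P'=P\cap X$ and $L'=L\cap X$.
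\end{proof}

\end{document}
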